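# Twist-periodic link homology at roots of unity, and the integral symmetry of HOMFLYPT homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an action of a divided power algebra on the reduced Khovanov–Rozansky complex over ℤ. In characteristic p it gives, for every m = p^r, a link homology that categorifies the HOMFLYPT polynomial at a root of unity and is invariant, up to shift, under m full twists of two parallel strands. The same holds for the Khovanov complex of a knot. On homology the action extends to the group scheme SL₂, which proves the Dunfield–Gukov–Rasmussen symmetry over ℤ and over every field. As an application, a nontrivial knot can be untied by t_{2k}-moves for only finitely many k.

## 1. Introduction

Normalize the HOMFLYPT polynomial by $P(\text{unknot})=1$ and
$$aP(L_+)+a^{-1}P(L_-)=zP(L_0),\qquad z=v^{1/2}+v^{-1/2}.$$
The usual quantum parameter satisfies $v=-q^2$. A *$t_{2m}$-move* inserts $2m$ positive half twists in two parallel, equally oriented strands. Two links are *$t_{2m}$-equivalent* if such moves and their inverses relate them.

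If $v^{2m}=1$ and $v^2\ne1$, the braid $\sigma_i^{2m}$ is a scalar in the Hecke algebra. So a $t_{2m}$-move multiplies $P$ by a monomial (Przytycki [Pr]). This finite order is a basic difference between quantum invariants at a root of unity and at generic $q$. We lift it to homology.

### Previous results

* Khovanov [Kh3] proposed to categorify at roots of unity using the stable category of $\Bbbk[\partial]/(\partial^p)$. Qi and Sussan [QS1, QS2] did this for the Jones polynomial. Colored versions, and versions based on Khovanov homology, are due to Qi, Robert, Sussan and Wagner [QRSW1, QRSW2, QRSW3]. These theories treat $2p$th roots of unity with $p$ prime. We know of no earlier link homology that lifts the finite order of $\sigma_i$. For example, the homology of $T(2,n)$ computed in [QS2, §5] has unbounded dimension as $n$ grows.
* Dunfield, Gukov and Rasmussen [DGR] conjectured that the symmetry $v\mapsto v^{-1}$ lifts to reduced triply graded homology. This was proved in characteristic zero by Oblomkov–Rozansky [OR] and Gorsky–Hogancamp–Mellit [GHM]. The latter proof uses a hard Lefschetz theorem for an operator $F_2$, and hard Lefschetz fails in characteristic $p$. Sano [Sa] constructed the corresponding operator on Khovanov homology over any ring.
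* A'Campo, Baader, Ferretti and Ryffel [ABFR] bounded the number of two-strand twist operations that untie a knot, assuming its HOMFLYPT polynomial is nontrivial.

### New results

Let $\Bbbk$ be ℤ or a field. Let $\Gamma$ be the divided power Hopf algebra over $\Bbbk$, with basis $F^{(k)}$ for $k\ge0$, where $F^{(k)}$ has *weight* $2k$. Our $\Gamma$-modules are graded by weight, recorded by $v$, and by an auxiliary degree, recorded by $a$. The degree in a complex of $\Gamma$-modules is called $\delta$.

The *totally reduced* triply graded homology is reduced at one point of each component. For a knot it is the usual reduced homology of [KR, Kh2].

**Theorem A.** To each oriented link $L$ with $\ell$ components is attached a complex $C(L)$ of graded $\Gamma$-modules, well defined up to quasi-isomorphism. Its cohomology $H(L;\Bbbk)$ is the totally reduced triply graded homology, regraded. It is finitely generated, with Euler characteristic $z^{\ell-1}P(L)$.

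In each $a$-degree $i$ and each degree $\delta$, the weight grading and the action of $\Gamma$ extend uniquely to a representation of the group scheme $SL_2$ over $\Bbbk$. In particular, for every weight $j$,
$$H^{i,j,\delta}(L;\Bbbk)\cong H^{i,-j,\delta}(L;\Bbbk).$$

Now let $\Bbbk$ have characteristic $p$, with $p=2$ allowed, and let $m=p^r$ with $r\geq 1$. The $F^{(k)}$ with $k<m$ span a local Hopf subalgebra $\Gamma_m$. For $r=1$ it is Khovanov's algebra $\Bbbk[F]/(F^p)$. By [Ri], the stable category of finite-dimensional graded $\Gamma_m$-modules is the bounded derived category modulo perfect complexes. Its Grothendieck ring is
$$\mathbb Z[a^{\pm1},v^{\pm1}]/(1+v^2+\dots+v^{2m-2}).$$
Let $\mathcal H_m(L)$ be the image of $C(L)$ in this stable category.

**Theorem B.** The link invariant $\mathcal H_m(L)$ has the following properties.

1. Its class is $z^{\ell-1}P(L)$, and it satisfies the skein triangles of Proposition 5.
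2. If $L'$ is obtained from $L$ by a $t_{2m}$-move, then
$$\mathcal H_m(L')\cong a^{-2m}v^{-m}\,\mathcal H_m(L).$$
3. Suppose $H(L;\Bbbk)$ and $H(L';\Bbbk)$ have weights in $[-w,w]$ and $m>w+1$. Then $\mathcal H_m(L)\cong\mathcal H_m(L')$ implies $H(L;\Bbbk)\cong H(L';\Bbbk)$.

**Theorem C.** The Khovanov complex of a knot is, after regrading, a complex of graded $\Gamma$-modules, well defined up to quasi-isomorphism. In characteristic $p$, its image in the stable category of $\Gamma_m$ categorifies the Jones polynomial at the same roots of unity. This image is invariant under $t_{2m}$-moves up to a grading shift.

**Theorem D.**

1. Let $K$ be a nontrivial knot, the closure of an $n$-strand braid with $c$ crossings. If $K$ is $t_{2k}$-equivalent to the unknot, then every prime power dividing $k$ is at most $c-n+2$. So there are only finitely many such $k$.
2. Links that are $t_{2p}$-equivalent for infinitely many primes $p$ have isomorphic $H(-;\mathbb Q)$.

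We treat only uncolored links and parallel twists, and we do not construct 3-manifold invariants.

The framework of dg modules over an algebra of dot-sliding homotopies, and the skein induction through Koszul objects, come from [GH, GHM]. Our $F$ is an integral form of $F_2/2$. The new ingredients are its divided powers, a replacement for hard Lefschetz that works over ℤ, and the use of $F$ as the $p$-differential.

## 2. Braids

### Rouquier complexes

Let $R=\Bbbk[X_1,\dots,X_n]$, with each $X_j$ of weight 1. On a bimodule, $X_j$ denotes the left action and $X_j'$ the right action. Put
$$S=R\otimes_{R^{S_n}}R,\qquad B_i=R\otimes_{R^{s_i}}R.$$
Let $\mathcal B_n$ be the category of finite sums of weight shifts of tensor products of the $B_i$, including $R$. Its objects are $S$-modules.

For complexes, the shift $t$ raises cohomological degree by one. The shift $v$ raises weight by one and lowers cohomological degree by one. Signs are governed by cohomological degree.

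Fix $i$ and write $B=B_i$. On both $B$ and $R$ put
$$\alpha=X_i-X_{i+1}'=X_i'-X_{i+1},\qquad \gamma=X_i-X_i'=X_{i+1}'-X_{i+1}.$$
Let $\mu:B\to R$ be multiplication, and let $\nu:R\to B$ send $1$ to $\alpha$. Then
$$\mu\nu=\alpha,\qquad \nu\mu=\alpha,\qquad \gamma\mu=0,\qquad \gamma\nu=0,\qquad \alpha\gamma=0. \tag{1}$$
With $R$ in cohomological degree zero, set
$$T_i=[\,t^{-1}B\xrightarrow{\mu}R\,],\qquad T_i^{-1}=[\,R\xrightarrow{\nu}v^{-1}B\,].$$
For a braid word $\beta$, let $T_\beta$ be the corresponding tensor product. Up to homotopy, these complexes satisfy the braid relations and $T_i^{-1}$ is inverse to $T_i$ ([Ro]; over ℤ, [EK, Kr]). In particular $\operatorname{End}(T_\beta)$ has cohomology only in degree zero.

### An integral dg algebra

Label the strands of a braid by $1,\dots,n$ in any order. Let $x_i$ and $x_i'$ be the variables at the left and right ends of strand $i$. Put
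$$z_i=x_i-x_i',\qquad \lambda_i=x_i+\sum_{j<i}z_j.$$
In $S$ we have $\sum z_i=0$. Expanding the second elementary symmetric polynomial then gives
$$\sum\lambda_iz_i=e_2(x')-e_2(x)=0.$$
So there is a graded commutative dg algebra
$$\mathcal A=S\otimes\frac{\Lambda(\xi_1,\dots,\xi_n)}{(\sum\xi_i)}\otimes\bigoplus_{k\ge0}\Bbbk\,u^{(k)},\qquad d\xi_i=z_i,\quad du^{(k)}=u^{(k-1)}\sum\lambda_i\xi_i.$$
Here $\xi_i$ has degree $v$, $u$ has degree $v^2$, and the $u^{(k)}$ are divided powers. The algebra depends only on the labelled permutation.

A *module* will mean a dg $\mathcal A$-module whose underlying complex is bounded above, with terms in $\mathcal B_n$. An *equivalence* is a map of modules that is a homotopy equivalence over $S$.

Let $M$ and $N$ be modules for composable labelled permutations. Then $M\otimes_RN$ is a module via
$$\xi_i=\xi_i^M+\xi_i^N,\qquad u=u^M+u^N-\sum_{j<i}\xi_i^M\xi_j^N. \tag{2}$$
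Indeed, the relations $z_i=z_i^M+z_i^N$, $x_i^N=x_i-z_i^M$ and $\sum z_i^M=0$ give
$$\begin{aligned}\sum_i(\lambda_i\xi_i-\lambda_i^M\xi_i^M-\lambda_i^N\xi_i^N)&=\sum_{j<i}z_j^N\xi_i^M+\sum_{i\le j}z_i^M\xi_j^N\\&=-d\sum_{j<i}\xi_i^M\xi_j^N.\end{aligned} \tag{3}$$
The element $u$ in (2) has divided powers, since it is the sum of $u^M$, $u^N$ and terms of square zero. The identities for divided powers hold because, over ℤ, the algebra $\mathcal A\otimes_R\mathcal A$ is torsion-free.

We will use two kinds of module supported at positions $i,i+1$. Take a square-zero operator $\xi$. Assign $\xi$ to the strand starting at position $i$, $-\xi$ to the strand starting at position $i+1$, and $0$ to all other strands. For every labelling, the differential equations become:

* if the two strands are exchanged, $[d,\xi]=\alpha$ and $[d,u]=\gamma\xi$;
* if they are not exchanged, $[d,\xi]=\gamma$ and $[d,u]=\alpha\xi$.

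By (1), $T_i$ with $\xi=\nu$ and $T_i^{-1}$ with $\xi=\mu$ are modules of the first kind, with $u^{(k)}=0$ for $k>0$. Formula (2) now makes every $T_\beta$ a module.

**Lemma 1.** Let $M,N$ be modules over the same $\mathcal A$, both homotopy equivalent over $S$ to $T_\beta$. Then there are equivalences $M\leftarrow Q\to N$.

*Proof.* Put $\bar{\mathcal A}=\mathcal A/S$, and let
$$Q=\bigoplus_{k\ge0}\mathcal A\otimes_S(\bar{\mathcal A}[1])^{\otimes k}\otimes_SM$$
be the normalized bar construction. The augmentation $Q\to M$ is an equivalence, with $S$-linear homotopy inverse $\iota:M\to Q$.

The complex $\operatorname{Hom}_{\mathcal A}(Q,N)$ has a complete filtration with quotients
$$\operatorname{Hom}_S\big((\bar{\mathcal A}[1])^{\otimes k},\operatorname{Hom}_S(M,N)\big).$$
The first argument is a complex of free modules in degrees $\le-2k$. The second has cohomology only in degree zero. So the $k$th quotient has cohomology only in degrees $\ge2k$.

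Restriction along $\iota$ is the projection to $k=0$, and is therefore an isomorphism on $H^0$. Lift a homotopy equivalence $M\to N$ through it. ∎

## 3. The link invariant

### Hochschild homology

For $M\in\mathcal B_n$, let $HH(M)$ be the homology of the Koszul complex $M\otimes\Lambda(\theta_2,\dots,\theta_n)$ with differential $\theta_j\mapsto X_j-X_j'$. Give $\theta_j$ degree $a^2$ and weight zero. We apply the additive functor $HH$ to complexes termwise.

**Lemma 2.**

1. On $HH(M)$ we have $X_j=X_j'$ for all $j$.
2. There is a natural isomorphism $HH(M\otimes N)\cong HH(N\otimes M)$.
3. For $M\in\mathcal B_n$, extended by one strand, there are natural quasi-isomorphisms
$$HH(M\otimes T_n)\to a^2HH(M),\qquad HH(M\otimes T_n^{-1})\to v^{-1}HH(M).$$
4. Over ℤ, $HH(M)$ is free abelian. Hence it commutes with change of coefficients.

*Proof.* Part 1 is clear for $j\ge2$, and $\sum(X_j-X_j')=0$.

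For part 2, note that $R=\Bbbk[e_1,X_2,\dots,X_n]$. So $HH$ is Hochschild homology relative to $\Bbbk[e_1]$. Our bimodules are free on each side, so both groups equal $\operatorname{Tor}^{R\otimes_{\Bbbk[e_1]}R}(M,N)$, with the two sides of $N$ exchanged.

For part 3, write $R_n$ for the ring in $n$ variables, and let $N$ be $B_n$ or $R_{n+1}$. Since $X_{n+1}-X_{n+1}'=-\gamma$ on $N$, the group $HH(M\otimes N)$ depends only on the $R_n$-bimodule structure of $N$. Put $N_0=R_{n-1}[X_n,X_n']$. As $R_n$-bimodules,
$$B_n=N_0[\alpha]/(\alpha\gamma)=N_0\oplus\alpha R_n[\alpha],\qquad R_{n+1}=R_n\oplus\alpha R_n[\alpha].$$
The map $\nu$ is an isomorphism onto the second summand. The map $\mu$ is the sum of the projection $N_0\to R_n$ and the identity of the second summand.

On $M\otimes N_0$ the element $\gamma$ is injective with cokernel $M$. So $N_0$ contributes $HH(M)$. The summand $R_n$ contributes $HH(M)\oplus a^2HH(M)$, and $\mu$ induces the inclusion of the first term. Both claims follow.

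For part 4, induct on $n$ and then on the length of a word in the $B_i$. Omitting shifts, we have the standard isomorphisms, valid over ℤ [EK, Kr]:
$$B_iB_j\cong B_jB_i\ \ (|i-j|>1),\qquad B_iB_i\cong B_i\oplus B_i,$$
$$B_iB_{i+1}B_i\oplus B_{i+1}\cong B_{i+1}B_iB_{i+1}\oplus B_i.$$
By induction, braid moves on the word do not affect the claim. They bring it to a word that either contains some $B_iB_i$ or contains the last generator at most once. In the first case the length drops. In the second, part 2 and the proof of part 3 express its $HH$ as a sum of copies of $HH$ of a word on fewer strands. ∎

### Closure

Call a labelling *adapted* if it lists the strands one component at a time, each component in the order in which it is traversed. Let $\bar x_s$ be the left variable of the first strand of component $s$, and put $\Xi_s=\sum_{i\in s}\xi_i$.

On $HH(M)$ the sum defining $\lambda_i$ telescopes, so $\lambda_i=\bar x_s$ for $i\in s$. Thus
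$$[d,\Xi_s]=0,\qquad [d,u]=\sum_s\bar x_s\Xi_s.$$
Take odd variables $\eta_s$ of degree $v$, and define
$$\operatorname{Cl}(M)=\Lambda(\eta_1,\dots,\eta_\ell)\otimes HH(M),\qquad d\eta_s=\bar x_s,\qquad F=u-\sum_s\eta_s\Xi_s. \tag{4}$$
Then $F$ and its divided powers commute with $d$. The functor $\operatorname{Cl}$ takes equivalences to quasi-isomorphisms. It is exact on sequences that split termwise over $S$.

Let $\delta$ be the sum of weight and cohomological degree. Then $F$ preserves $\delta$ and $d$ raises it by one. Graded by $\delta$, $\operatorname{Cl}(M)$ is therefore a complex of graded $\Gamma$-modules, on which $v$ is the weight shift.

For a word $\beta$ with exponent sum $e$, set
$$C(\beta)=a^{-(e+n-1)}\,v^{(n-\ell-e)/2}\operatorname{Cl}(T_\beta). \tag{5}$$
Its underlying complex is the totally reduced Khovanov–Rozansky complex.

### Invariance

Let $E$ be the lattice generated by the edges of the closed braid diagram, modulo one relation per crossing: the two incoming edges have the same sum as the two outgoing edges. It is $H^1$ of the underlying graph, so it is free. It acts on $HH(T_\beta)$.

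Let $U$ be the lattice with basis the homotopies $\xi_c$, one for each crossing $c$. Define $d:U\to E$ by $d\xi_c=\alpha_c$. The Koszul dg algebra
$$\operatorname{Sym}(E)\otimes\Lambda(U)\otimes\Lambda(\eta_1,\dots,\eta_\ell)$$
acts on $\operatorname{Cl}(T_\beta)$. Identity (3) uses only linear relations that hold in $E$. So in this algebra
$$F=u-\sum_s\eta_s\Xi_s,\qquad u\in\Lambda^2U,\qquad dF=-\sum_c\gamma_c\xi_c. \tag{6}$$
The last expression acts as zero, by (1).

**Lemma 3.** Up to isomorphism, the resulting complex of $\Gamma$-modules is the same for all choices of one base edge $\bar x_s$ on each component and of an element $F$ satisfying (6).

*Proof.* Moving a base edge changes $\bar x_s$ by $d\zeta$ for some $\zeta\in U$. The substitution $\eta_s\mapsto\eta_s+\zeta$ identifies the two complexes and preserves (6). So we may fix the base edges.

Two choices of $F$ now differ by a cycle in $\Lambda^2U$. Splitting $U$ into $\ker d$ and a complement shows that these cycles form $\Lambda^2(\ker d)$.

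We claim that the $\Xi_s$ span $\ker d$. Each passage of a strand through a crossing defines a difference of edges, incoming minus outgoing. Suppose $\sum n_c\alpha_c=0$ in $E$. After subtracting multiples of the defining relations, we get a vanishing combination of these differences in the free group on the edges. In it, the coefficients of the two passages through $c$ differ by $n_c$. The coefficients must be constant along each component $s$, say equal to $y_s$. Hence $\sum n_c\xi_c=\sum y_s\Xi_s$, proving the claim.

So the two choices differ by $\sum\zeta_s\Xi_s$ with $d\zeta_s=0$. The automorphism $\eta_s\mapsto\eta_s-\zeta_s$ carries one to the other. All these substitutions are defined over ℤ, so they respect divided powers. ∎

**Proposition 4.** Up to quasi-isomorphism of complexes of $\Gamma$-modules, $C(\beta)$ depends only on the closure of $\beta$.

*Proof.* Lemma 3 gives independence of the adapted labelling. Lemma 1 gives independence of the word representing a braid. The data in (6) depend only on the closed diagram, so Lemmas 2(2) and 3 give invariance under conjugation.

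For a stabilization $\beta\sigma_n^{\pm1}$, the new crossing has $\gamma_c=0$ in $E$ and contributes nothing to any $\Xi_s$. So the element $F$ for $\beta$ also satisfies (6) for $\beta\sigma_n^{\pm1}$. By naturality, the maps of Lemma 2(3) commute with the $\bar x_s$ and with the homotopies of $\beta$. Hence they commute with every $F^{(k)}$. The normalization (5) cancels their shifts. ∎

We write $C(L)$ for this invariant.

## 4. Skein triangles and the proof of Theorem A

Let $V$ be the standard representation of $SL_2$, and put $W=V\oplus\Bbbk^2$. The character of $W$ is $v+2+v^{-1}=z^2$.

**Proposition 5.** Let $L_\pm$ and $L_0$ be the closures of $\beta\sigma_i^{\pm1}$ and $\beta$. In the derived category of graded $\Gamma$-modules there is a triangle
$$a^{-1}C(L_-)\to C(L_0)\otimes W^{\otimes\epsilon}\to a\,C(L_+)\to a^{-1}C(L_-)[1].$$
Here $\epsilon=0$ if the two strands at the crossing lie on the same component of $L_\pm$, and $\epsilon=1$ otherwise.

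*Proof.* We use two modules of the first kind, both with $u^{(k)}=0$ for $k>0$. One is $J=R\otimes\Lambda(\kappa)$, where $d\kappa=\alpha$ and $\xi$ is multiplication by $\kappa$. The other is
$$D=[\,R\oplus(vt)^{-1}B\to v^{-1}B\oplus v^{-1}R\,],$$
$$d(r,b)=(\nu r+b,\,-\mu b),\qquad \xi(b,r)=(\mu b+r,\,-\nu r).$$
The module equations follow from (1).

The first summands of $D$ form a submodule, giving a termwise split sequence
$$0\to T_i^{-1}\to D\to v^{-1}T_i\to0.$$
The formulas $(r,b)\mapsto r\kappa$ and $(b,r)\mapsto\mu b+r$ define a map of modules $D\to v^{-1}J$. It is termwise split surjective with contractible kernel, so it is an equivalence. We obtain a triangle
$$\operatorname{Cl}(T_\beta\otimes T_i^{-1})\to v^{-1}\operatorname{Cl}(T_\beta\otimes J)\to v^{-1}\operatorname{Cl}(T_\beta\otimes T_i)\to. \tag{7}$$

Choose a labelling adapted to both $\beta$ and $\beta\sigma_i$, as follows. The components meeting the crossing come first and consist of strands $1,\dots,k$. In $\beta$, strand $k$ ends at position $i+1$, and a strand $h<k$ ends at position $i$. In one closure the strands $1,\dots,k$ form a single component. In the other they form two components, $1,\dots,h$ and $h+1,\dots,k$.

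Let $\Theta_1$ and $\Theta_2$ be the sums of the $\xi_j^\beta$ over these two ranges. By (2), on $T_\beta\otimes J$ we have $u=u^\beta-\Theta_2\kappa$. We omit the terms of the other components, which do not change.

*Case $\epsilon=0$.* Here $d\kappa=x_1-x_{h+1}$. Put $\eta_2=\eta_1-\kappa$, so that $d\eta_2=x_{h+1}$. Then
$$F=u^\beta-\Theta_2\kappa-\eta_1(\Theta_1+\Theta_2)=u^\beta-\eta_1\Theta_1-\eta_2\Theta_2.$$
Hence $\operatorname{Cl}(T_\beta\otimes J)\cong\operatorname{Cl}(T_\beta)$.

*Case $\epsilon=1$.* Here $d\kappa=d\Theta_2=x_{h+1}-x_1$. The elements $\kappa'=\kappa-\Theta_2$ and $\eta'=\eta_2-\eta_1-\Theta_2$ are closed, and
$$\begin{aligned}F&=u^\beta-\Theta_2\kappa-\eta_1(\Theta_1+\kappa)-\eta_2(\Theta_2-\kappa)\\&=u^\beta-\eta_1(\Theta_1+\Theta_2)+\eta'\kappa'.\end{aligned}$$
Hence $\operatorname{Cl}(T_\beta\otimes J)\cong\operatorname{Cl}(T_\beta)\otimes\Lambda(\eta',\kappa')$. The last factor, with $F=\eta'\kappa'$, is $vW$.

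Substituting into (7) and applying (5) gives the proposition. ∎

Let $G=SL_2$ over $\Bbbk$, with Borel subgroup $\mathsf B$. A weight-graded $\Gamma$-module that is finitely generated over $\Bbbk$ is the same as a finitely generated $\mathsf B$-module. Call it *good* if it extends to $G$. The next lemma is a standard consequence of the geometry of $\mathbb P^1$ (compare [Ja, II.4]).

**Lemma 6.** The extension to $G$ is unique. Good modules are closed under kernels, cokernels and extensions of $\mathsf B$-modules.

*Proof.* Let $\mathcal L$ be the exact functor sending a $\mathsf B$-module $M$ to the associated $G$-equivariant sheaf on $G/\mathsf B=\mathbb P^1_\Bbbk$. Its restriction to the base point is $M$.

If $M$ is a $G$-module, then $\mathcal L(M)\cong M\otimes\mathcal O$, so $M\cong H^0(\mathcal L(M))$ as a $G$-module. This gives uniqueness. It also shows that $\mathsf B$-maps between good modules are $G$-maps, which handles kernels and cokernels.

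For good $M$ we also get $H^*(\mathcal L(M)(-1))=0$. Conversely, suppose this vanishing holds. For any coherent sheaf $\mathcal F$, Beilinson's resolution of the diagonal gives a triangle
$$R\Gamma(\mathcal F(-1))\otimes\mathcal O(-1)\to R\Gamma(\mathcal F)\otimes\mathcal O\to\mathcal F\to,$$
where $R\Gamma$ denotes derived global sections. So $H^0(\mathcal L(M))\otimes\mathcal O\to\mathcal L(M)$ is an isomorphism. Restricting it to the base point shows that $M$ is good.

Thus goodness is equivalent to this vanishing, which passes to extensions. ∎

*Proof of Theorem A.* Consider the links whose homology is finitely generated and good in every $a$-degree and $\delta$-degree. Unlinks are among them: by (4) and (5), their homology is free of graded rank $(a+a^{-1})^{\ell-1}$, in weight zero.

Suppose $L_0$ and one of $L_\pm$ are in this class. Then so is the other, by Lemma 6 and the long exact sequence of Proposition 5.

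Now induct on the number of crossings in a closed braid diagram. Crossing changes turn it into a diagram of an unlink, and each smoothing has fewer crossings. So every link is in the class. The same induction identifies the Euler characteristic. Finally, the Weyl element of $SL_2(\Bbbk)$ exchanges weights $j$ and $-j$. ∎

## 5. Roots of unity: proof of Theorem B

Part 1 follows from Theorem A and Proposition 5. For the other parts we need two facts about $\Gamma_m$. It is a Frobenius algebra, so free modules are injective. Its socle has weight $2(m-1)$.

**Lemma 7.**

1. Let $I$ be a complex of graded free $\Gamma_m$-modules, bounded below in both $\delta$ and weight, with finite-dimensional total cohomology. Then $I$ is perfect.
2. If $m>w+1$, the functor to the stable category is fully faithful on complexes whose cohomology is finite-dimensional with weights in $[-w,w]$.

*Proof.* We may work in one $a$-degree at a time.

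(1) Since $I$ is a bounded below complex of injectives, $\operatorname{Hom}(v^j\Bbbk,I[i])$ is computed by the weight $j$ part of its socle. So it vanishes for all $i$ when $j$ is below a fixed bound.

The $i$th term of the minimal free resolution of $v^j\Bbbk$ is generated in weights $\ge j+2i$. Since $H(I)$ is finite-dimensional, the same group vanishes when $j+2i$ is above a fixed bound.

So for large $i$ it vanishes for all $j$. Hence $I$ has finite injective dimension and is perfect.

(2) Take two such complexes $X,Y$, which we may assume finite-dimensional. Put $Z=X^*\otimes Y$. Its cohomology has weights $\ge-2w>-2(m-1)$.

Let $Q$ be the minimal complete resolution of $\Bbbk$. Thus $Q^{\le0}$ is the free resolution and $Q^{\ge1}$ is the injective resolution. Derived morphisms $X\to Y$ are computed by $\operatorname{Hom}(Q^{\le0},Z)$, and stable morphisms by $\operatorname{Hom}(Q,Z)$ [Bu]. The terms of $Q^{\ge1}$ are free on generators of weight $\le-2(m-1)$. So $\operatorname{Hom}(Q^{\ge1},Z)$ is acyclic, and the two groups agree. ∎

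Lemma 7(2) proves Theorem B(3). It remains to prove periodicity.

### A model for m full twists

For the moment work over ℤ, with any $m\ge1$. Take generators $e_j$ of degree $t^{-1}v^{2j-1}$ and $f_j$ of degree $t^{-1}v^{2j-2}$. Define
$$M_m=[\,Be_m\to Bf_m\to\cdots\to Be_1\to Bf_1\to\alpha Be_0\,],$$
$$de_j=\gamma f_j,\qquad df_j=\alpha e_{j-1}\qquad(1\le j\le m).$$
The last term is a copy of $R$, and the last map is $\mu$.

This is the standard minimal complex of $T_i^{2m}$. To see this over ℤ, note that $B\otimes T_i\simeq vB$. By induction and Gaussian elimination, $T_i^{2m}$ is homotopy equivalent to a complex with these terms. That complex is exact except at its left end, because $T_i$ is quasi-isomorphic to a shifted invertible bimodule. Now
$$\ker\mu=\gamma B,\qquad \operatorname{Ann}_B\gamma=\alpha B,\qquad \operatorname{Ann}_B\alpha=\gamma B.$$
So exactness forces the maps to be those displayed, up to sign.

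Define
$$\xi f_j=e_j,\qquad \xi e_j=0,$$
$$u^{(k)}e_j=(-1)^k\binom{m-j}{k}e_{j+k},\qquad u^{(k)}f_j=(-1)^k\binom{m-j}{k}f_{j+k}. \tag{8}$$
Then $\xi^2=0$, $[\xi,u]=0$, $u^{(k)}=u^k/k!$ and $[d,\xi]=\gamma$. Also $[d,u]$ vanishes on the $e$-terms, where for $j=0$ we use $\alpha\gamma=0$. Finally,
$$[d,u]f_j=-(m-j)\alpha e_j+(m-j+1)\alpha e_j=\alpha\xi f_j.$$
So $[d,u]=\alpha\xi$. The equations for the divided powers follow because $M_m$ is torsion-free. Thus $M_m$ is a module of the second kind, over ℤ and hence over $\Bbbk$.

### Proof of Theorem B(2)

Place the two parallel strands so that they run positively around the braid axis, and apply Alexander's algorithm away from them. Then $L$ and $L'$ are the closures of $\beta$ and $\beta\sigma_i^{2m}$ for some $\beta$ and $i$. By Lemma 1, we may compute $C(L')$ from $T_\beta\otimes M_m$.

Now let $m=p^r$ and $\operatorname{char}\Bbbk=p$. Then
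$$\binom mk=0\quad(0<k<m),\qquad (-1)^k\binom{m-1}k=1\quad(0\le k<m). \tag{9}$$

By the first identity, the subcomplex $R=\alpha Be_0$ of $M_m$ is killed by $u^{(k)}$ for $0<k<m$. It is also killed by $\xi$. So we get an exact sequence of complexes of $\Gamma_m$-modules
$$0\to\operatorname{Cl}(T_\beta)\to\operatorname{Cl}(T_\beta\otimes M_m)\to I\to0.$$

Forget the differential. Then $M_m/R=Y\otimes(Be\oplus Bf)$, where $Y$ has basis $y_1,\dots,y_m$, with $e_j=y_j\otimes e$ and $f_j=y_j\otimes f$. The operators (8) act only on $Y$, while $\xi$ acts only on the other factor.

Accordingly $I=Y\otimes I'$. By (2) and (4), $F$ is the sum of the operator $u$ on $Y$ and an operator on $I'$, compatibly with divided powers. So this is a tensor product of $\Gamma_m$-modules.

By the second identity in (9), $u^{(k)}y_1=y_{k+1}$ for $0\le k<m$. Thus $Y$ is free of rank one over $\Gamma_m$. Over a Hopf algebra, the tensor product of a free module with any module is free. So every term of $I$ is free.

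The complex $I$ is bounded below in $\delta$ and in weight. Its cohomology is finite-dimensional by Theorem A. By Lemma 7(1) it is perfect, so the first map in the exact sequence is a stable isomorphism. Raising $e$ by $2m$ in (5) gives the shift $a^{-2m}v^{-m}$. ∎

**Example.** The trefoil $\widehat{\sigma^3}$ has homology $a^{-2}V\oplus a^{-4}\Bbbk[1]$. For $m=2$, the module $V$ is free, and $\Bbbk[1]\cong v^{-2}\Bbbk$ in the stable category. So $\mathcal H_2=a^{-4}v^{-2}\Bbbk$. This agrees with the theorem, since $\sigma^3$ is obtained from $\sigma^{-1}$ by a $t_4$-move.

## 6. Untwisting: proof of Theorem D

(1) Put $g=(c-n+1)/2$. If the braid has $c_-$ negative crossings, then $\operatorname{Cl}(T_\beta)$ has weights $\ge-c_-$. By (5), $C(K)$ has weights $\ge-g$. By the symmetry in Theorem A, its cohomology over any field has weights in $[-g,g]$.

Suppose $m=p^r$ divides $k$ and $m>c-n+2=2g+1$. A $t_{2k}$-move is a composite of $t_{2m}$-moves. So by Theorem B(2), $X=C(K;\mathbb F_p)$ is stably isomorphic to a one-dimensional module. Hence $X\otimes X^*$ is stably isomorphic to $\mathbb F_p$.

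The cohomology of $X\otimes X^*$ has weights in $[-2g,2g]$. By Lemma 7(2), it is one-dimensional. So $\dim H(K;\mathbb F_p)=1$. Lemma 2(4) and universal coefficients give $\dim H(K;\mathbb Q)\le1$.

We now use two published results. There is a spectral sequence from $H(K;\mathbb Q)$ to reduced rational Khovanov homology (Rasmussen [Ra]). The reduced Khovanov homology of a nontrivial knot has rank greater than one (Kronheimer–Mrowka [KM]). Together they contradict the last inequality.

(2) By Theorem B(2), for infinitely many $p$ we have $\mathcal H_p(L')\cong(a^{-2p}v^{-p})^{N_p}\mathcal H_p(L)$ for some integer $N_p$. The $a$-degrees and weights of both homologies are bounded independently of $p$, by finite generation over ℤ.

For large $p$, Lemma 7(2) shows that $\mathcal H_p(L)\ne0$, so the $a$-grading forces $N_p=0$. Theorem B(3) then gives $H(L;\mathbb F_p)\cong H(L';\mathbb F_p)$. For large $p$ these have the same graded dimensions as the rational homologies. ∎

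## 7. Khovanov homology: proof of Theorem C

Replace $\mathcal B_n$ by Bar-Natan's category of dotted cobordisms on $n$ strands, in which two dots on one component vanish [BN]. Make the following substitutions.

* $R$ is the identity tangle, and $B_i$ is the cup-cap tangle.
* $X_j$ and $X_j'$ are $(-1)^j$ times a dot at the $j$th left and right endpoint.
* $\mu$ is the saddle, and $\nu$ is $(-1)^i$ times the reverse saddle.
* Weight is half the quantum degree, normalized so that a dot has weight 1 and $\mu$ has weight 0.
* $HH$ is planar closure followed by Khovanov's TQFT.

We check each input to the proofs of Proposition 4 and Theorem B(2).

On $B_i$, the elements $X_i+X_{i+1}$ and $X_iX_{i+1}$ vanish, as do their primed versions. So $S$ acts on all tensor products of the $B_i$. Neck-cutting gives (1).

The complex $T_\beta$ is, up to shift, the Khovanov complex of the braid. It is a braid invariant and is invertible up to homotopy [BN]. So the module structures of Section 2 and Lemma 1 apply unchanged.

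Parts 1 and 2 of Lemma 2 hold by planar isotopy. Part 3 holds, with the usual shifts, by the Reidemeister I equivalence. That equivalence is local and therefore natural in $M$.

For a knot, $\Xi_1=\sum\xi_i=0$. We omit $\eta_1$, and $F=u$ acts on the Khovanov complex itself. The proof of Lemma 3 shows that $\ker(d:U\to E)=0$, so (6) determines $F$ uniquely. The proof of Proposition 4 now gives invariance, with the usual normalization of the Khovanov complex. The Euler characteristic is the unreduced Jones polynomial with $v=-q^2$, up to an overall monomial.

Finally, $T_i^{2m}$ again has the minimal complex $M_m$ ([Kh1, §6.2]; see also [CK]). Its last term is read as $R$, on which $u^{(k)}$ acts by $(-1)^k\binom mk\nu$ for $k>0$. The module equations used only (1) and the vanishing of $\gamma$ on $R$. The argument of Section 5 then produces a quotient $I$ that is a bounded complex of finite free $\Gamma_m$-modules. This proves invariance under $t_{2m}$-moves up to shift. ∎

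## References

* [ABFR] L. A'Campo, S. Baader, L. Ferretti, L. Ryffel, *Two strand twisting*, New York J. Math. 30 (2024), 774–782.
* [BN] D. Bar-Natan, *Khovanov's homology for tangles and cobordisms*, Geom. Topol. 9 (2005).
* [Bu] R.-O. Buchweitz, *Maximal Cohen–Macaulay modules and Tate cohomology*, AMS, 2021.
* [CK] B. Cooper, V. Krushkal, *Categorification of the Jones–Wenzl projectors*, Quantum Topol. 3 (2012).
* [DGR] N. Dunfield, S. Gukov, J. Rasmussen, *The superpolynomial for knot homologies*, Experiment. Math. 15 (2006).
* [EK] B. Elias, D. Krasner, *Rouquier complexes are functorial over braid cobordisms*, Homology Homotopy Appl. 12 (2010).
* [GH] E. Gorsky, M. Hogancamp, *Hilbert schemes and y-ification of Khovanov–Rozansky homology*, Geom. Topol. 26 (2022).
* [GHM] E. Gorsky, M. Hogancamp, A. Mellit, *Tautological classes and symmetry in Khovanov–Rozansky homology*, arXiv:2103.01212.
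* [Ja] J. C. Jantzen, *Representations of algebraic groups*, 2nd ed., AMS, 2003.
* [Kh1] M. Khovanov, *A categorification of the Jones polynomial*, Duke Math. J. 101 (2000).
* [Kh2] M. Khovanov, *Triply-graded link homology and Hochschild homology of Soergel bimodules*, Internat. J. Math. 18 (2007).
* [Kh3] M. Khovanov, *Hopfological algebra and categorification at a root of unity: the first steps*, arXiv:math/0509083.
* [KM] P. Kronheimer, T. Mrowka, *Khovanov homology is an unknot-detector*, Publ. Math. IHÉS 113 (2011).
* [KR] M. Khovanov, L. Rozansky, *Matrix factorizations and link homology II*, Geom. Topol. 12 (2008).
* [Kr] D. Krasner, *Integral HOMFLY-PT and sl(n)-link homology*, Int. J. Math. Math. Sci. (2010).
* [OR] A. Oblomkov, L. Rozansky, *Dualizable link homology*, arXiv:1905.06511.
* [Pr] J. Przytycki, *t_k-moves on links*, arXiv:math/0606633.
* [QRSW1] Y. Qi, L.-H. Robert, J. Sussan, E. Wagner, *A categorification of the colored Jones polynomial at a root of unity*, arXiv:2111.13195.
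* [QRSW2] Y. Qi, L.-H. Robert, J. Sussan, E. Wagner, *Symmetries of equivariant Khovanov–Rozansky homology*, arXiv:2306.10729.
* [QRSW3] Y. Qi, L.-H. Robert, J. Sussan, E. Wagner, *Colored Khovanov homology theories at prime roots of unity*, arXiv:2610.01122.
* [QS1] Y. Qi, J. Sussan, *On some p-differential graded link homologies*, arXiv:2009.06498.
* [QS2] Y. Qi, J. Sussan, *On some p-differential graded link homologies II*, arXiv:2108.10722.
* [Ra] J. Rasmussen, *Some differentials on Khovanov–Rozansky homology*, Geom. Topol. 19 (2015).
* [Ri] J. Rickard, *Derived categories and stable equivalence*, J. Pure Appl. Algebra 61 (1989).
* [Ro] R. Rouquier, *Categorification of the braid groups*, arXiv:math/0409593.
* [Sa] T. Sano, *A y-ification of Khovanov homology*, arXiv:2602.17435.
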